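# The price of robustness in hypothesis testing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a hypothesis can be tested with $n$ observations. How many are needed when the data are corrupted? We determine the worst case up to constant factors, with no assumption on the hypothesis. On a sample space with $k$ points, the total-variation distance to the hypothesis can be estimated from $O(n^2\log(2+k/n^2))$ observations. Quadratic bounds were previously known for special classes, such as label-invariant hypotheses. Under Huber contamination, $O(n^2)$ observations suffice on any measurable space. Finally, a procedure that withstands i.i.d. corruption with $n$ observations withstands a data-dependent adversary with $O(n^3\log^2K)$ observations, where $K$ is the number of ways to alter a point. This improves the bound $O(n^4\log^2K)$ of Blanc and Valiant. All three bounds are matched by lower bounds that hold for every procedure.

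## 1 Introduction

Fix a measurable space $(\Omega,\mathcal F)$. A hypothesis is a nonempty set of probability measures on it, and a test is a measurable function with values in $[0,1]$. Write $d$ for the total-variation (TV) distance between measures or sets of measures. Write $R(\mathcal P,\mathcal Q)$ for the infimum over tests of the sum of the two worst-case errors. The letters $c,C$ denote positive absolute constants, which may change between occurrences.

Testability is characterized by the following result. The dominated case is due to Le Cam and Kraft (Kraft, 1955), and the general case to Larsson, Ramdas and Ruf (2026).

**Theorem 1.1.** *For all $\mathcal P,\mathcal Q$, the number $1-R(\mathcal P,\mathcal Q)$ is the TV distance between the weak-$*$ closures of $\operatorname{co}(\mathcal P)$ and $\operatorname{co}(\mathcal Q)$ among the finitely additive measures. If $\mathcal P\cup\mathcal Q$ is dominated, the closures can be omitted.*

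Robust statistics is a main reason to dispense with domination, since TV balls and contamination neighborhoods are usually not dominated (Huber and Strassen, 1973). Theorem 1.1 applies both to a hypothesis and to its neighborhoods, but it does not compare the two problems. This paper asks whether a testable hypothesis is also robustly testable, and at what cost.

Call $\mathcal P$ **$(n,\varepsilon)$-testable** if some test $\phi$ on $\Omega^n$ satisfies
$$
\mathbb E_{\mu^n}[\phi]\le\tfrac13\quad\text{for }\mu\in\mathcal P,\qquad \mathbb E_{\nu^n}[\phi]\ge\tfrac23\quad\text{whenever }d(\nu,\mathcal P)>\varepsilon .
$$
A *tolerant* test must also accept every law within a given distance of $\mathcal P$. Doing this at all distances amounts to estimating $d(\nu,\mathcal P)$ (Parnas, Ron and Rubinfeld, 2006).

**Example 1.2.** For fixed $\varepsilon$, testing the uniform law on $k$ points takes order $\sqrt k$ observations (Paninski, 2008). Estimating the distance to it takes order $k/\log k$ (Valiant and Valiant, 2011).

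Chakraborty et al. (2022) showed that the gap is at most quadratic, up to logarithms, for hypotheses invariant under relabelling of $\Omega$. For general hypotheses they obtained partial results. Our first theorem settles the general case, and the estimator is simply the distance from the empirical measure $\hat\nu_N$.

**Theorem 1.3.** *Let $|\Omega|=k$ and let $\mathcal P$ be $(n,\varepsilon)$-testable. For every $\nu$ and $N$,*
$$
\mathbb E\,\big|d(\hat\nu_N,\mathcal P)-d(\nu,\mathcal P)\big|\le\varepsilon+C\sqrt{\frac{n^2\log(2+k/n^2)}{N}} .
$$

This gives a description of testability that involves neither tests nor priors. Let $n(\varepsilon)$ be the least $n$ for which $\mathcal P$ is $(n,\varepsilon)$-testable. Let $N(\varepsilon)$ be the least $N$ for which the left side above is at most $\varepsilon$ for all $\nu$. Markov's inequality and Theorem 1.3 give
$$
n(6\varepsilon)\le N(\varepsilon),\qquad N(2\varepsilon)\le C\varepsilon^{-2}n(\varepsilon)^2\log(2+k).
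$$
So, up to a square and a logarithm, a hypothesis is testable exactly when samples inherit their distance to it.

The dependence on $k$ cannot be removed.

**Example 1.4.** Let $\Omega$ consist of the points of $[0,1]$ together with its nonempty finite subsets. Let $\mathcal P$ consist of the laws $\frac12\sigma+\frac12\delta_S$, where $S$ is a finite subset and $\sigma$ is a law on $S$. Then $O(\varepsilon^{-2})$ observations suffice to test $\mathcal P$: check that about half of them are sets, that these sets coincide, and that they contain the other observations. A finitely supported law on $[0,1]$ is at distance $1/2$ from $\mathcal P$, whereas Lebesgue measure is at distance $1$. No fixed sample size distinguishes these two cases.

For Huber's contamination model this obstruction disappears. Put
$$
\mathcal P_r=\{(1-r)\mu+r\sigma:\ \mu\in\mathcal P,\ \sigma\text{ any probability measure}\}.
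$$

**Theorem 1.5.** *Let $(\Omega,\mathcal F)$ be arbitrary and $r,\delta\in(0,1)$. If $\mathcal P$ is $(n,\varepsilon)$-testable, then $\mathcal P_r$ is $(N,\varepsilon+\delta)$-testable for all $N\ge Cn^2/((1-r)^2\delta^2)$.*

Both theorems are optimal, including the logarithm in the first.

**Theorem 1.6.** *For each $\varepsilon>0$ there are $c_\varepsilon>0$ and $n_\varepsilon$ such that the following hold for $n\ge n_\varepsilon$.*

*(a) For every $k\ge n^2$, some $(n,\varepsilon)$-testable $\mathcal P$ on $k$ points has this property: estimating $d(\nu,\mathcal P)$ within $1/50$, with probability $2/3$ for all $\nu$, requires $c_\varepsilon n^2\log(2+k/n^2)$ observations.*

*(b) For some $(n,\varepsilon)$-testable $\mathcal P$, the hypothesis $\mathcal P_{3/4}$ is not $(N,1/25)$-testable for any $N\le c_\varepsilon n^2$.*

So far the corrupted observations have been i.i.d. We next allow the corruption to depend on the sample, following Blanc et al. (2022). A *corruption model with $K\ge2$ options* consists of measurable maps $T_1,\dots,T_K:\Omega\to\Omega$ and a measurable cost $\rho:\Omega\times[K]\to[0,\infty]$. The map $T_1$ is the identity, and $\rho(\cdot,1)=0$. An adversary attaches a label $Z_i\in[K]$ to each $X_i\sim\mu$, and the statistician sees $T_{Z_i}(X_i)$.

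- An *oblivious* adversary fixes a kernel $g$ with $\int\rho\,d(\mu\otimes g)\le1$ and draws the labels independently from $g(\cdot\mid X_i)$. Let $\mathcal O(\mu)$ be the set of resulting laws of one observation.
- An *adaptive* adversary first inspects $X_1,\dots,X_N$. It then chooses any labels, possibly at random, with $\sum_i\rho(X_i,Z_i)\le N$.

Erasing a fraction of the data is a model with $K=2$. Replacing a fraction by arbitrary points of a $k$-point space is a model with $K=k+1$. Let $R_n^{\rm ob}$ and $R_N^{\rm ad}$ be the minimax risks against the two kinds of adversary.

**Theorem 1.7.** *Let $(\Omega,\mathcal F)$, $\mu$ and the corruption model be arbitrary. Let $\Lambda$ be the law of $n\le N$ points drawn without replacement from an adaptively corrupted sample of size $N$. Then*
$$
d\big(\Lambda,\operatorname{co}\{\nu^n:\nu\in\mathcal O(\mu)\}\big)\le C\Big(\frac{n^3\log^2K}{N}\Big)^{1/3}.
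$$
*Consequently, for all $\mathcal P,\mathcal Q$,*
$$
R_N^{\rm ad}(\mathcal P,\mathcal Q)\le R_n^{\rm ob}(\mathcal P,\mathcal Q)+C\Big(\frac{n^3\log^2K}{N}\Big)^{1/3}.
$$

The first bound also applies to any other decision problem with bounded loss. In the worst case, no procedure improves on subsampling.

**Theorem 1.8.** *For each $\alpha>0$ there are $c_\alpha>0$ and $n_\alpha$ with the following property. For all $n\ge n_\alpha$ and $K\ge2$, there are hypotheses on a finite space and a corruption model with $K$ options such that*
$$
R_n^{\rm ob}\le\alpha,\qquad R_N^{\rm ad}\ge\tfrac1{30}\quad\text{for all }N\le c_\alpha n^3\log^2K .
$$
*If in addition $N\ge n^2$, then $R_N^{\rm ad}\ge9/10$. For $K=2$, the adversary just erases at most a prescribed fraction of the data.*

This is a worst case over corruption models, and a particular model may cost less. We do not claim that the outer exponent $1/3$ in Theorem 1.7 is optimal.

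The closest earlier work is that of Blanc and Valiant (2025). Answering a question of Blanc et al. (2022), they showed that subsampling achieves error $\eta$ with $N=O(n^4\log^2K/\eta^4)$, and that some dependence on $\log K$ is necessary. Theirs is the best general upper bound known to us, and it can also be used to derive a weaker polynomial form of Theorem 1.3. Canonne et al. (2023) separated the two adversaries for Gaussian mean testing. For dense graphs, Fischer and Newman (2007) proved that testability implies estimability of the distance. Fischer and Fortnow (2006) refuted this for Boolean properties by placing a certificate inside the object, as we do in Example 1.4 and Theorem 1.6. Recent characterizations of sequential and finite-precision testability (Ramdas, 2026; Boeken et al., 2026) concern the existence of tests rather than this comparison.

Several of our tools are borrowed. Lemma 2.2 is a form of the conditioning argument of Raghavendra and Tan (2012), which Blanc and Valiant brought to this subject. Theorem 1.7 needs a different argument, in which the sample is enlarged one point at a time. That argument uses chaining with mutual information (Asadi, Abbe and Verdú, 2018) and variance penalization (Maurer and Pontil, 2009). The lower bounds build on the linear systems of Bogdanov, Obata and Trevisan (2002), the conflict graph of Feige et al. (1996), and the square-root verification protocols of Aaronson and Wigderson (2009) and Chakrabarti, Cormode and McGregor (2009).

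Section 2 proves Theorems 1.3 and 1.5, and Section 3 proves Theorem 1.7. Appendix A contains two combinatorial lemmas. Appendices B and C prove Theorems 1.6 and 1.8.

## 2 Labelled samples and the quadratic bounds

We write $I$ for mutual information and $\mathrm{KL}$ for relative entropy. For a test $\phi$ on $n$ observations, put $\Phi(\xi)=\mathbb E_{\xi^n}[\phi]$. For a finite list $Y$, let $U(Y)$ be the average of $\phi$ over ordered $n$-tuples of distinct positions in $Y$. Set $U(Y)=0$ if $Y$ has fewer than $n$ entries.

**Lemma 2.1.** *Let $X_1,\dots,X_N$ be independent, let $J\subset[N]$ be fixed, and let $V$ be any random variable with at most $e^B$ values. Then $\sum_{i\notin J}I(X_i;X_J,V)\le B$.*

*Proof.* By independence and the chain rule, the sum is at most $I(X_{J^c};X_J,V)=I(X_{J^c};V\mid X_J)\le B$. ∎

The next lemma makes a labelled sample nearly i.i.d. while moving the law of the unlabelled points only slightly.

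**Lemma 2.2.** *Let $t=100n^2$ and $N\ge\max(4t,B)$. Let $W_i=(X_i,Z_i)\in\Omega\times\{0,1\}$ for $i\le N$, where the $X_i$ are i.i.d. with law $\nu$. Let $V$ take at most $e^B$ values. Assume that permuting the $W_i$ does not change the law of $(W_1,\dots,W_N,V)$.*

*For $s<t$, let $\mathcal G_s=\sigma(V,W_1,\dots,W_s)$, let $\xi$ be the conditional law of $W_{s+1}$ given $\mathcal G_s$, and let $\xi_\Omega$ be its first marginal. For some $s<t$,*
$$
\mathbb E\,d\big(\mathrm{Law}(W_{s+1},\dots,W_{s+n}\mid\mathcal G_s),\xi^n\big)\le\tfrac1{10},\qquad \mathbb E\,d(\xi_\Omega,\nu)\le\sqrt{(B+t)/N}.
$$

*Proof.* The conditional laws exist, because the joint law has a density with respect to $\nu^N$ times a counting measure. Let $\gamma$ be the product of $\nu$ and a fair coin, and put
$$
a_j=\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(W_{j+1}\mid\mathcal G_j)\,\|\,\gamma\big).
$$
Exchangeability and convexity show that $a_j$ is nondecreasing. The chain rule gives
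$$
\sum_{j<N}a_j\le I(X_1,\dots,X_N;V)+N\log2\le2N .
$$
Hence $0\le a_j\le4$ for $j\le N/2$.

Again by the chain rule and exchangeability,
$$
\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(W_{s+1},\dots,W_{s+n}\mid\mathcal G_s)\,\|\,\xi^n\big)=\sum_{j<n}(a_{s+j}-a_s).
$$
The sum of the right side over $0\le s<t$ telescopes to at most $\sum_{j<n}4j\le2n^2$. For some $s$ it is therefore at most $1/50$, and Pinsker's inequality gives the first bound.

Now apply Lemma 2.1 to $J=[s]$ and $(V,Z_1,\dots,Z_s)$. It yields $\mathbb E\,\mathrm{KL}(\xi_\Omega\|\nu)\le(B+s)/(N-s)$. Pinsker's inequality gives the second bound. ∎

*Proof of Theorem 1.3.* Let $\phi$ be the given test. Since $\Phi$ is continuous, we may assume that $\mathcal P$ is closed. Put $t=100n^2$ and $B=t\log(e+ek/t)$. There are at most $e^B$ empirical measures of $t$ points, and $B\le Cn^2\log(2+k/n^2)$. We may assume $N\ge4B$, since otherwise the claim is trivial.

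Let $\hat D=d(\hat\nu_N,\mathcal P)$ and $r=\mathbb E\hat D$. One observation changes $\hat D$ by at most $1/N$, so $\operatorname{Var}\hat D\le1/N$ by the Efron–Stein inequality. It suffices to prove $|r-d(\nu,\mathcal P)|\le\varepsilon+C\sqrt{B/N}$.

*Upper bound on $r$.* Let $\mu\in\mathcal P$. Sampling $n$ indices with and without replacement differ by at most $n^2/(2N)$ in TV, so $\mathbb E\,\Phi(\hat\mu_N)\le1/2$. With probability at least $1/4$ we therefore have $\Phi(\hat\mu_N)<2/3$, and hence $d(\hat\mu_N,\mathcal P)\le\varepsilon$. The variance bound gives $\mathbb E\,d(\hat\mu_N,\mathcal P)\le\varepsilon+2/\sqrt N$. Coupling the samples from $\mu$ and $\nu$ point by point, and minimizing over $\mu$, we get
$$
r\le d(\nu,\mathcal P)+\varepsilon+2/\sqrt N .
$$

*Lower bound on $r$.* Choose a nearest point $\mu^*\in\mathcal P$ as a function of $\hat\nu_N$. Write $\mu^*=\hat\nu_N\wedge\mu^*+\hat D\sigma$, with $\sigma$ a probability measure. Given the sample, draw independent labels with
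$$
\mathbb P(Z_i=1)=\frac{(\hat\nu_N\wedge\mu^*)(X_i)}{\hat\nu_N(X_i)} .
$$
Independently of the labels, let $V$ be the empirical measure of $t$ draws from $\sigma$. Lemma 2.2 applies and provides $s$ and $\xi$.

Take $W_{s+1},\dots,W_{s+n}$, keep the points labelled $1$, and replace the others by independent draws from $V$. By exchangeability we could equally use $n$ random distinct positions. Allowing for repeated indices in $[N]$ and in $[t]$, the resulting law is within $n^2/(2N)+n^2/(2t)\le1/100$ of the mixture $\mathbb E[(\mu^*)^n]$.

The same operation turns $\xi^n$ into $(\mu')^n$, where
$$
\mu'=\xi(\,\cdot\times\{1\})+\xi(Z=0)\,V .
$$
Since $V$ is $\mathcal G_s$-measurable, Lemma 2.2 gives $\mathbb E\,\Phi(\mu')\le\frac13+\frac1{100}+\frac1{10}<\frac12$. Thus $d(\mu',\mathcal P)\le\varepsilon$ with probability at least $1/4$.

On the other hand, $d(\nu,\mu')\le r+\Delta$, where $\Delta=|\xi(Z=0)-r|+d(\xi_\Omega,\nu)$. By exchangeability, $\xi(Z=0)$ is the conditional expectation of the fraction of zeros among $Z_{s+1},\dots,Z_N$. That fraction is within $t/N$ of the fraction among all labels. Given the sample, the latter has mean $\hat D$ and variance at most $1/N$. Therefore
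$$
\mathbb E\Delta\le t/N+2/\sqrt N+\sqrt{(B+t)/N}\le C\sqrt{B/N}.
$$
By Markov's inequality, some outcome has both $d(\mu',\mathcal P)\le\varepsilon$ and $\Delta\le5\mathbb E\Delta$. Hence $d(\nu,\mathcal P)\le r+\varepsilon+C\sqrt{B/N}$. ∎

*Proof of Theorem 1.5.* Every law is within $1-r$ of $\mathcal P_r$, so assume $\delta<1-r$. After a majority vote, which multiplies $n$ by a constant, both errors of $\phi$ are at most $1/100$. Let $\ell=\lceil(1-r-\delta/2)N\rceil$, and let $T$ be the minimum of $U$ over all subsamples of size $\ell$. We reject when $T>1/10$.

Suppose $\nu=(1-r)\mu+r\sigma$ with $\mu\in\mathcal P$. With probability at least $0.99$, at least $\ell$ observations come from $\mu$. On the first $\ell$ of them, $U$ has mean at most $1/100$. So the rejection probability is at most $0.11$.

Conversely, suppose that $\nu$ is accepted with probability greater than $1/3$, so that $\mathbb ET\le0.7$. Label a minimizing subsample by $1$, breaking ties uniformly, and label the other points by $0$. Choose $n'\le Cn/(1-r)$ so that $n'$ random positions contain at least $n$ ones with probability $0.99$.

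Define a test on $n'$ labelled points by applying $\phi$ to the first $n$ points labelled $1$, and rejecting if there are too few. Its expectation is at most $0.71$. Apply Lemma 2.2 with $n'$ in place of $n$, with $t=100(n')^2$, and with constant $V$. We always have
$$
\xi(Z=1)\ge(\ell-t)/N\ge1-r-\delta/2-t/N>0 .
$$
Let $\mu'=\xi(\cdot\mid Z=1)$. Under $\xi^{n'}$ the new test has expectation at least $\Phi(\mu')$, so $\mathbb E\,\Phi(\mu')\le0.81$. Thus $d(\mu',\mathcal P)\le\varepsilon$ with probability greater than $1/6$.

For some such outcome we also have $d(\xi_\Omega,\nu)\le6\sqrt{t/N}$. Since $\xi_\Omega\ge\xi(Z=1)\mu'$, it follows that
$$
d(\nu,\mathcal P_r)\le6\sqrt{t/N}+\delta/2+t/N+\varepsilon\le\varepsilon+\delta .\qquad∎
$$

## 3 The case of an adaptive adversary

In Section 2 we could afford to move the underlying law by a small constant. Now the law $\mu$ and the budget must be respected exactly. Put
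$$
L=\log(2K),\qquad\eta=(n^3L^2/N)^{1/3}.
$$
Let $\phi$ be any test on $(\Omega\times[K])^n$, and let $\Phi^*$ be the supremum of $\Phi(\mu\otimes g)$ over kernels of cost at most $1$.

**Proposition 3.1.** *With the maximum taken over labels satisfying $\sum_i\rho(X_i,z_i)\le N$,*
$$
\mathbb E\max_z U\big((X_i,z_i)_{i\le N}\big)\le\Phi^*+C\eta .
$$

*Proof of Theorem 1.7.* Compose any test on $\Omega^n$ with the maps $T_z$ and apply the proposition. The expectation of the test under $\Lambda$ exceeds its supremum over $\{\nu^n:\nu\in\mathcal O(\mu)\}$ by at most $C\eta$. All these laws are dominated by $(\sum_z\mu\circ T_z^{-1})^n$, so Theorem 1.1 gives the first claim. For the second, run an oblivious test on a random subsample. ∎

We now prepare the proof of the proposition. We may assume $\eta\le1/4$.

**Reduction to a finite space.** A kernel $g$ of cost $u>1$ becomes admissible when mixed with option $1$, the latter having weight $1-1/u$. Hence every kernel of cost $u$ satisfies
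$$
\Phi(\mu\otimes g)\le\Phi^*+n(u-1)_+ .\tag{3.1}
$$
We make three simplifications, each at a loss of at most $2\eta$.

First, options costing more than $n/\eta$ are used on at most a fraction $\eta/n$ of the sample. We turn them into copies of option $1$. Second, we round $\rho$ down to a multiple of $\eta/n$. By (3.1), this raises $\Phi^*$ by at most $\eta$. Third, we choose a finite measurable partition of $\Omega$ on whose cells each $\rho(\cdot,z)$ is constant, and a test $\phi'$ depending only on cells and labels, such that $\int\max_{z\in[K]^n}|\phi-\phi'|\,d\mu^n\le\eta$. This is possible because linear combinations of indicators of rectangles are dense in $L^1(\mu^n)$.

So from now on $\Omega$ is finite and $\rho\le n/\eta$.

**Smoothing.** For a finite multiset $Y$ in $\Omega\times[K]$, let $\bar U(Y)$ be the expectation of $U$ after each point is deleted independently with probability $1/2$. Given a probability measure $\xi$, let $Y$ be a Poisson process with intensity $2n\xi$. Then
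$$
F(\xi):=\mathbb E\,\bar U(Y)=p_n\Phi(\xi),\qquad p_n=\mathbb P(\mathrm{Poisson}(n)\ge n)\ge\tfrac12 .
$$
For a labelled point $w$, define
$$
\psi(w,Y)=\bar U(Y+\delta_w)-\bar U(Y),\qquad h(w)=\mathbb E\,\psi(w,Y),\qquad v(w)=\mathbb E\,\psi(w,Y)^2 .
$$
Here $|\psi|\le1/2$, and $h,v$ depend on $\xi$. Differentiating the Poisson weights shows that $F$ has gradient $2nh$ and second partial derivatives bounded by $Cn^2$.

Encode the deletions by independent signs. The differences $\bar U(Y)-\bar U(Y-\delta_w)$, for $w\in Y$, are the correlations of $U$ with these signs. Their squares sum to at most $1/4$, by Bessel's inequality. The Mecke formula for Poisson processes then gives
$$
\int v\,d\xi=\frac1{2n}\,\mathbb E\sum_{w\in Y}\big(\bar U(Y)-\bar U(Y-\delta_w)\big)^2\le\frac1{8n}.\tag{3.2}
$$

**Penalization.** Put
$$
\Pi(u)=\eta\,e^{n(u-1)/\eta},\qquad G(\xi)=F(\xi)-\Pi\Big(\int\rho\,d\xi\Big).
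$$
Then $\Pi(u)\ge n(u-1)_+$ for all $u$, and $\Pi(u)\le\eta$ for $u\le1$.

Fix $M\ge N$, and let $\xi=\hat\mu_M\otimes g$ maximize $G$ over kernels $g$. Let $u=\int\rho\,d\xi$ and $\kappa=\Pi'(u)/(2n)$. The gradient of $G$ at $\xi$ is $2n(h-\kappa\rho)$. Define
$$
f(x)=\max_z\,(h-\kappa\rho)(x,z).
$$
Mass can be moved freely between the labels of a point, so optimality implies
$$
(h-\kappa\rho)(x,z)=f(x)\quad\text{on the support of }\xi .\tag{3.3}
$$
Comparison with the kernel that always chooses option $1$ gives $\Pi(u)\le2$. Thus $\kappa\le1/\eta$ and $u\le3$.

The function $f$ depends on the sample. The main step is to show that it hardly overfits.

**Lemma 3.2.** *With $\lambda=(n^3L^2/M)^{1/3}$,*
$$
\mathbb E\Big[\int f\,d\hat\mu_M-\int f\,d\mu\Big]\le C\lambda/n .
$$

*Proof.* We approximate $f$ by functions $f_j$ that carry little information about the sample. For $j\ge0$, put
$$
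\lambda_j=2^{-j}\lambda,\qquad s_j=16^j\lceil L/\lambda\rceil ,
$$
and let $\kappa_j$ be $\kappa$ rounded down to a multiple of $8^{-j}\eta/n$. Given the sample, draw independent Poisson processes $Y_{j,i}$, $i\le s_j$, with intensity $2n\xi$. Set
$$
a_j(w)=\frac1{s_j}\sum_{i\le s_j}(\psi-\lambda_j\psi^2)(w,Y_{j,i})-\kappa_j\rho(w),\qquad f_j(x)=\max_z a_j(x,z).
$$
Since option $1$ is free, $|f_j|\le1$.

*Step 1: accuracy.* Condition on the sample and fix $w$. The variable $A=\psi-\lambda_j\psi^2$ has mean $h-\lambda_jv$ and variance at most $2v$. For $\tau=\pm\lambda_j/8$, the inequality $e^y\le1+y+y^2$ on $[-1,1]$ gives
$$
\mathbb E\,e^{\tau(A-\mathbb EA)}\le e^{|\tau|\lambda_jv/4}.
$$
An average of $s_j$ copies therefore deviates from its mean by more than $\lambda_jv/4+y$ with probability at most $2e^{-s_j\lambda_jy/8}$.

Note that $s_j\lambda_j\ge8^jL$ and $|\kappa-\kappa_j|\rho\le8^{-j}$. A union bound over the $K$ labels provides random variables $R_j(x)\ge0$, each with conditional $L^2$ norm at most $C8^{-j}$, such that at every $(x,z)$,
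$$
h-\kappa\rho-\tfrac54\lambda_jv-R_j\ \le\ a_j\ \le\ h-\kappa\rho-\tfrac34\lambda_jv+R_j .\tag{3.4}
$$
In particular, $|f_j-f|\le\lambda_j+R_j$.

Write $\Delta_j=f_{j+1}-f_j$ and $S_j=R_j+R_{j+1}$. Since $\frac54\lambda_{j+1}\le\frac34\lambda_j$, (3.4) gives
$$
\Delta_j(x)\ge-S_j(x)\quad\text{for every }x .\tag{3.5}
$$
Together with (3.3), it also gives
$$
\Delta_j(x)\le S_j(x)+\tfrac54\lambda_jv(x,z)\quad\text{on the support of }\xi .\tag{3.6}
$$

*Step 2: information.* Let $\mathcal D_j$ be the list of all Poisson processes and rounded multipliers at levels up to $j$. Given the sample, draw $(X,Z)\sim\xi$ independently of these processes. Let $X'\sim\mu$ be independent of everything. Let $p_j,q_j$ be the mass functions of $(\mathcal D_j,X)$ and $(\mathcal D_j,X')$, and put $H_j^2=\sum(\sqrt{p_j}-\sqrt{q_j})^2$. We claim that
$$
H_j\le C4^j\lambda/n .\tag{3.7}
$$

Generate the processes by first drawing their sizes and uniform indices in $[M]$, independently of the sample, and then drawing labels from $g$. Condition on the sizes and indices. Let $t$ be the total size and $J$ the set of indices. Then $\mathcal D_j$ is determined by $X_J$ and a variable with at most $e^B$ values, where
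$$
B=t\log K+\sum_{i\le j}\log(1+8^in/\eta^2).
$$
The point $X$ is $X_i$ for an independent uniform index $i$. The squared Hellinger distance is jointly convex, at most $2$, and at most the relative entropy. Use the bound $2$ for $i\in J$ and Lemma 2.1 for $i\notin J$. Since $\mathbb Et\le Cns_j$ and $\lambda\le\eta$, we get
$$
H_j^2\le\frac{\mathbb E[2t+B]}{M}\le\frac{C16^jnL^2}{\lambda M}=\frac{C16^j\lambda^2}{n^2},
$$
which proves (3.7).

*Step 3: chaining.* The increment $\Delta_j$ is determined by $\mathcal D_{j+1}$. With $p=p_{j+1}$ and $q=q_{j+1}$,
$$
\mathbb E\Delta_j(X)-\mathbb E\Delta_j(X')\le\mathbb E_p\big[(\Delta_j)_+(1-q/p)_+\big]+\mathbb E_q\big[(\Delta_j)_-(1-p/q)_+\big].
$$
The factors $(1-q/p)_+$ and $(1-p/q)_+$ lie in $[0,1]$. Their $L^2$ norms, under $p$ and $q$ respectively, are at most $2H_{j+1}$. Apply (3.6) to the first term and (3.5) to the second. By Cauchy–Schwarz, (3.2) and (3.7), the right side is at most
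$$
\tfrac54\lambda_j\,\mathbb E\,v(X,Z)+C8^{-j}H_{j+1}\le C2^{-j}\lambda/n .
$$
Also $\mathbb Ef_0(X)-\mathbb Ef_0(X')\le2H_0\le C\lambda/n$. Finally, $f_j\to f$ in $L^1$ at both $X$ and $X'$. Summing over $j$ proves the lemma. ∎

*Proof of Proposition 3.1.* Let $V_M=\mathbb E\max_gG(\hat\mu_M\otimes g)$. Given the maximizer $\xi$ for $M$ points, label the next point $X_{M+1}$ by an option attaining $f(X_{M+1})$. Call this labelled point $w$. The measure
$$
\xi'=\xi+\frac{\delta_w-\xi}{M+1}
$$
has first marginal $\hat\mu_{M+1}$. By (3.3), the first-order term of $G(\xi')-G(\xi)$ is
$$
\frac{2n}{M+1}\Big(f(X_{M+1})-\int f\,d\hat\mu_M\Big).
$$

The Taylor remainder of $F$ is at most $Cn^2/M^2$ in absolute value. Along the segment from $\xi$ to $\xi'$, the exponent in $\Pi$ rises by at most $n^2/(\eta^2M)\le1$. Hence $\Pi''\le2en^2\kappa/\eta$ there. We have $\kappa\rho(w)\le1$, because $|h|\le1/2$ and option $1$ is free. The remainder of the penalty is therefore at most
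$$
\frac{Cn^2\kappa\,(\rho(w)^2+u^2)}{\eta M^2}\le\frac{Cn^3}{\eta^2M^2}.
$$
Taking expectations and using Lemma 3.2, we obtain
$$
V_M-V_{M+1}\le\frac{C(n^3L^2)^{1/3}}{M^{4/3}}+\frac{Cn^3}{\eta^2M^2}.
$$
The sum of the right side over $M\ge N$ is at most $C\eta$.

Since $\Omega$ is finite and $G$ is uniformly continuous, $V_M\to\max_gG(\mu\otimes g)$. This limit is at most $p_n\Phi^*$ by (3.1). Thus $V_N\le p_n\Phi^*+C\eta$.

Finally, the empirical measure $\zeta$ of any admissibly labelled sample satisfies $U\le\Phi(\zeta)+n^2/N$ and $p_n\Phi(\zeta)\le G(\zeta)+\eta$. Since $p_n\ge1/2$ and $n^2/N\le\eta$, the proposition follows. ∎

## References

- Aaronson, S. and Wigderson, A. (2009). Algebrization: a new barrier in complexity theory. *ACM Trans. Comput. Theory* 1.
- Asadi, A., Abbe, E. and Verdú, S. (2018). Chaining mutual information and tightening generalization bounds. *NeurIPS*.
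- Blanc, G., Lange, J., Malik, A. and Tan, L.-Y. (2022). On the power of adaptivity in statistical adversaries. *COLT*.
- Blanc, G. and Valiant, G. (2025). Adaptive and oblivious statistical adversaries are equivalent. *STOC*.
- Boeken, P., Skapinakis, E., Genin, K. and Mooij, J. M. (2026). Topological criteria for hypothesis testing with finite-precision measurements. arXiv:2601.13946.
- Bogdanov, A., Obata, K. and Trevisan, L. (2002). A lower bound for testing 3-colorability in bounded-degree graphs. *FOCS*.
- Canonne, C., Hopkins, S., Li, J., Liu, A. and Narayanan, S. (2023). The full landscape of robust mean testing: sharp separations between oblivious and adaptive contamination. *FOCS*.
- Chakrabarti, A., Cormode, G. and McGregor, A. (2009). Annotations in data streams. *ICALP*.
- Chakraborty, S., Fischer, E., Ghosh, A., Mishra, G. and Sen, S. (2022). Exploring the gap between tolerant and non-tolerant distribution testing. *APPROX/RANDOM*.
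- Feige, U., Goldwasser, S., Lovász, L., Safra, S. and Szegedy, M. (1996). Interactive proofs and the hardness of approximating cliques. *J. ACM* 43.
- Fischer, E. and Fortnow, L. (2006). Tolerant versus intolerant testing for Boolean properties. *Theory Comput.* 2.
- Fischer, E. and Newman, I. (2007). Testing versus estimation of graph properties. *SIAM J. Comput.* 37.
- Huber, P. J. and Strassen, V. (1973). Minimax tests and the Neyman–Pearson lemma for capacities. *Ann. Statist.* 1.
- Kraft, C. (1955). Some conditions for consistency and uniform consistency of statistical procedures. *Univ. California Publ. Statist.* 2.
- Larsson, M., Ramdas, A. and Ruf, J. (2026). A complete characterization of testable hypotheses. arXiv:2601.05217.
- Maurer, A. and Pontil, M. (2009). Empirical Bernstein bounds and sample variance penalization. *COLT*.
- Paninski, L. (2008). A coincidence-based test for uniformity given very sparsely sampled discrete data. *IEEE Trans. Inform. Theory* 54.
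- Parnas, M., Ron, D. and Rubinfeld, R. (2006). Tolerant property testing and distance approximation. *J. Comput. System Sci.* 72.
- Raghavendra, P. and Tan, N. (2012). Approximating CSPs with global cardinality constraints using SDP hierarchies. *SODA*.
- Ramdas, A. (2026). A complete characterization of sequential testability and change detectability in i.i.d. models. arXiv:2609.05752.
- Valiant, G. and Valiant, P. (2011). The power of linear estimators. *FOCS*.
- Valiant, G. and Valiant, P. (2017). An automatic inequality prover and instance optimal identity testing. *SIAM J. Comput.* 46.

## A Some combinatorial results

The first lemma is a version of a result of Bogdanov, Obata and Trevisan (2002).

**Lemma A.1.** *There are absolute constants $D$ and $c_0>0$ such that, for all large $m$, there is a family $E$ of three-element subsets of $[m]$ with these properties:*

- *$100m\le|E|\le200m$;*
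- *each element of $[m]$ lies in at most $D$ triples;*
- *any $c_0m$ or fewer triples have linearly independent indicator vectors over $\mathbb F_2$.*

*Proof.* Draw $200m$ triples of independent uniform indices. A given $j$ triples sum to zero only if their $3j$ indices can be matched in equal pairs. This has probability at most $(3j/m)^{3j/2}$. For small $c_0$,
$$
\sum_{1\le j\le c_0m}\binom{200m}{j}\Big(\frac{3j}m\Big)^{3j/2}\le\sum_{j\ge1}(C\sqrt{c_0})^j<\frac14 .
$$
Delete each triple that has a repeated index, or an index lying in more than $D$ triples. A triple is deleted with probability at most $3/m+1800/D$, which we make at most $1/8$. So at least half of the triples survive with probability at least $3/4$. ∎

For an assignment $\theta\in\mathbb F_2^m$, let $A\theta\in\mathbb F_2^E$ list its sums over the triples. For $b\in\mathbb F_2^E$, let $\operatorname{val}(b)$ be the largest fraction of coordinates on which $b$ agrees with some $A\theta$. If $|E|\ge100m$ and $b$ is uniform, Hoeffding's inequality gives
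$$
\mathbb P(\operatorname{val}(b)>0.6)\le2^me^{-2m}.\tag{A.1}
$$
The *planted prior* is the law of $A\theta$ for uniform $\theta$.

**Lemma A.2.** *Let "conflict" be a symmetric relation on a finite space. Let $\xi\le\mu$ be measures, with $\mu$ a probability measure. Suppose that $p=(\xi\otimes\xi)(\text{conflict})>0$, and that each point conflicts with a set of $\xi$-mass at most $\omega$. Then $n\ge2$ draws from $\mu$ contain no conflicting pair with probability at most $C(1+n\omega)/(n^2p)$.*

*Proof.* Mark each draw with probability $d\xi/d\mu$, and let $S$ count the conflicting pairs of marked draws. Then $\mathbb ES\ge n^2p/4$ and $\operatorname{Var}S\le\mathbb ES+n^3p\,\omega$. Apply Chebyshev's inequality. ∎

## B Proof of Theorem 1.6

**The hypothesis.** Arrange $m=q\ell$ binary variables in $q$ rows of length $\ell$, with $q$ large. If $q\ge\ell$, place a copy of one family from Lemma A.1 on each column. If $q<\ell$, place a copy on each row. Let $E$ be the union of the copies.

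The points of $\Omega$ are partial assignments of two kinds. A *row point* assigns values to one row, and a *triple point* assigns values to one triple of $E$. There are at most $Cq2^\ell$ points. Two points conflict if they give different values to the same variable.

Partition $\Omega$ into $O(q)$ cells. The row points of each row form one cell. If $q\ge\ell$, the triple points over all copies of one triple form a cell. If $q<\ell$, the triple points within one row form a cell. Each cell touches at most three rows, and each row is touched by at most $D+1$ cells.

Let $\pi$ spread mass $1/2$ evenly over the row cells and mass $1/2$ evenly over the triple cells. Every cell has mass at most $1/(2q)$, with equality for row cells. We may pad $\Omega$ with dummy points, which form one more cell of mass zero.

Let $\mathcal P$ consist of the laws that have cell marginal $\pi$ and are supported on the points consistent with a single assignment $\theta$. Every non-dummy cell contains a point consistent with any given $\theta$. So for $\nu$ with cell marginal $\pi$,
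$$
d(\nu,\mathcal P)=\min_\theta\nu(\text{points inconsistent with }\theta).\tag{B.1}
$$

**The hypothesis is $(C_\varepsilon\sqrt q,\varepsilon)$-testable.** Put $\gamma=\varepsilon/(4D+18)$. A known law on $O(q)$ points can be tested against all laws at distance at least $\gamma$, with both errors at most $1/3$, from $O(\sqrt q/\gamma^2)$ observations (Valiant and Valiant, 2017). Apply this test to the cell marginal, and also reject if the sample contains a conflict. Members of $\mathcal P$ never produce conflicts. It remains to treat $\nu$ with $d(\nu,\mathcal P)>\varepsilon$ whose cell marginal is within $\gamma$ of $\pi$.

Put $\tilde\nu=\sum_S\pi(S)\nu(\cdot\mid S)$, choosing the conditional law arbitrarily on null cells. Then $d(\tilde\nu,\mathcal P)>\varepsilon-\gamma$. Identify each row $i$ with its row cell, and let $p(S,i)$ be the probability that independent draws from $\nu(\cdot\mid S)$ and $\nu(\cdot\mid i)$ conflict. Choose each row $i$ of $\theta$ at random from $\nu(\cdot\mid i)$. Then (B.1) gives
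$$
\varepsilon-\gamma\le\sum_S\pi(S)\sum_{i\text{ touched by }S}p(S,i).
$$
Call a cell bad if $\nu(S)<\pi(S)/2$. Bad cells have total $\pi$-mass at most $2\gamma$. The terms involving a bad cell therefore contribute at most $(2D+8)\gamma$, and the other terms contribute at least $\varepsilon/2$.

Let $\xi$ be the restriction of $\tilde\nu/2$ to the good cells. Then $\xi\le\nu$, and Lemma A.2 applies with $p\ge\varepsilon/(16q)$ and $\omega\le C/q$. So $C_\varepsilon\sqrt q$ observations reveal a conflict with probability at least $2/3$.

**The distance is hard to estimate.** For $b\in\mathbb F_2^E$, define $\nu_b$ as follows. With probability $1/2$, draw a uniform row point. Otherwise draw a uniform triple $e$, and a uniform assignment to it with sum $b_e$. By (B.1),
$$
d(\nu_b,\mathcal P)=1-2^{-\ell-1}-\operatorname{val}(b)/8 .
$$
Under the planted prior, $\operatorname{val}(b)=1$. Under the uniform prior, (A.1) shows that the distance is larger by at least $1/20$, with probability at least $0.99$.

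Let $N\le c_0q\ell/10$. By a Chernoff bound, with probability at least $0.99$ none of the $\min(q,\ell)$ copies is sampled more than $c_0\max(q,\ell)$ times. The distinct sampled triples are then linearly independent, so the corresponding coordinates of $b$ are uniform under both priors. The two mixtures of $\nu_b^N$ are thus within $0.01$ in TV. Hence no estimator has accuracy $1/50$ with probability $2/3$.

For (a), take $q=\lfloor(n/C_\varepsilon)^2\rfloor$ with $C_\varepsilon$ large, and take the largest $\ell$ with $Cq2^\ell\le k$. Then $q\ell\ge c_\varepsilon n^2\log(2+k/n^2)$.

For (b), take the same $q$ and $\ell=2$. If $b=A\theta$, exactly a quarter of the $\nu_b$-mass of each cell is consistent with $\theta$, so $\nu_b\in\mathcal P_{3/4}$. If $\operatorname{val}(b)\le0.6$, then $d(\nu_b,\mathcal P)\ge4/5$, so $d(\nu_b,\mathcal P_{3/4})\ge1/20$. The same two priors complete the proof. ∎

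## C Proof of Theorem 1.8

Let $E$ be given by Lemma A.1, and let $0<\beta\le1/2$. A *noisy equation* for $b$ is a pair $(e,y)$, where $e\in E$ is uniform and the bit $y$ equals $b_e$ with probability $(1+\beta)/2$.

**Lemma C.1.** *Let $m$ be large and $N\le cm/\beta^2$. Consider the law of $N$ noisy equations under the planted prior, and under the uniform prior conditioned on $\operatorname{val}(b)\le0.6$. These two laws are within $1/200$ in TV.*

*Proof.* By (A.1), removing the conditioning has a negligible effect for large $m$. The same is true of generating the $N$ equations from a Poisson sample of mean size $2cm/\beta^2$. It therefore suffices to compare the Poisson samples.

Given $b$, the data for different triples are independent. Relative to the average over $b_e$, the data for $e$ have density $1+(-1)^{b_e}u_e$. Here $u_e=\tanh(S_e\operatorname{artanh}\beta)$, and $S_e$ is the number of zeros minus the number of ones.

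Let $s=2cm/(\beta^2|E|)$ be the expected number of observations per triple. Under the uniform prior the $u_e$ are independent and centered, and
$$
\tau:=\mathbb Eu_e^2\le4\beta^2(s+s^2\beta^2)\le8c .
$$
The likelihood ratio of the planted mixture is $\sum_J\prod_{e\in J}u_e$, summed over all $J\subset E$ whose indicator vectors add to zero. Every nonempty such $J$ has more than $c_0m$ members. The $\chi^2$ divergence is therefore at most
$$
\sum_{j>c_0m}\binom{200m}{j}\tau^j\le\sum_{j\ge1}(C\tau/c_0)^j,
$$
which is as small as we wish when $c$ is small. ∎

Put $\beta=a/n$, where $a$ is a large constant depending on $\alpha$. We give two constructions, according to the size of $K$. In each, $\mu_b$ is obtained from a noisy equation by a fixed randomization, and
$$
\mathcal P=\{\mu_b:\operatorname{val}(b)\le0.6\},\qquad\mathcal Q=\{\nu_\theta:\theta\in\mathbb F_2^m\}.
$$
Here $\nu_\theta$ is the image of $\mu_{A\theta}$ under a corruption rule determined by $\theta$. Unused options are copies of the identity.

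**The case $2\le K\le8$.** Let $m=n$. The space consists of the triple points of $E$ and an erasure symbol $*$. Conflicts are as in Appendix B. Under $\mu_b$, draw a noisy equation $(e,y)$ and then a uniform assignment to $e$ with sum $y$. Each triple point has mass $(1\pm\beta)/(8|E|)$.

Erasing a point costs $1/r$, where $1-r=(1+\beta/2)/8$. The rule for $\theta$ erases every point inconsistent with $\theta$. Under $\mu_{A\theta}$ it keeps a point with probability $(1+\beta)/8$.

The oblivious test decides for $\mathcal P$ if it sees a conflict. It never errs under $\mathcal Q$. Under $\mu_b\in\mathcal P$, every conflict-free set has mass at most $(1+\beta/5)/8$, whereas the unerased part $\xi\le\mu_b$ has mass at least $(1+\beta/2)/8$.

Form a random set by including each point $w$ independently with probability $\xi(w)/\mu_b(w)$. Remove all members that conflict with another member. What remains is conflict-free, and the expected mass removed is at most $16|E|\,(\xi\otimes\xi)(\text{conflict})$. Hence Lemma A.2 applies with $p\ge c\beta/n$ and $\omega\le C/n$. The error is at most $C/a\le\alpha$.

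**The case $K\ge9$.** Let $\ell=\lfloor\frac13\log_2(K-1)\rfloor$ and $m=n\ell^2$. Regard $\theta$ as $n$ matrices $\theta_1,\dots,\theta_n\in\mathbb F_2^{\ell\times\ell}$. Under $\mu_b$, an observation is with equal probability a noisy equation or a *probe* $(i,u)$, uniform on $[n]\times\mathbb F_2^\ell$. The adversary may annotate these points:

- A probe may receive, at no cost, a claimed value of $\theta_iu$.
- An equation $(e,y)$ may receive three claimed matrix rows, one for the row containing each variable of $e$. This is free if the claimed values of the three variables sum to $y$. Otherwise it is a *mismatch* and costs $1/r$, where $r=(1-\beta/2)/4$.

Annotated points cannot be altered. There are at most $2^{3\ell}+1\le K$ options. The rule for $\theta$ annotates every point truthfully. Under $\mu_{A\theta}$ it produces a mismatch with probability $(1-\beta)/4$.

An equation and a probe conflict if a claimed row of $\theta_i$, multiplied by $u$, differs from the corresponding entry of the claimed $\theta_iu$. Under any corruption of $\mu_b$, each point conflicts with mass at most $\omega=C/n$. The oblivious test decides for $\mathcal P$ if it sees a conflict or an unannotated point. It never errs under $\mathcal Q$.

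Consider an oblivious corruption of $\mu_b\in\mathcal P$, and let $c_1\le1/40$ be a small absolute constant. If unannotated points have mass at least $c_1\beta$, the error is at most $e^{-c_1a}\le\alpha$. Otherwise, annotate them arbitrarily for the purpose of the analysis. The mismatches then have mass at most $r+c_1\beta$.

Define $\theta$ by choosing, for each row of each $\theta_i$, a vector that is least likely to conflict with a random probe of matrix $i$. Two distinct vectors have different products with half of all $u$. So every other vector conflicts with such a probe with probability at least $1/4$.

Since $\operatorname{val}(b)\le0.6$, annotating truthfully according to this $\theta$ would give mismatches of mass at least $(1-\beta/5)/4$. Equations with a claimed row different from that of $\theta$ therefore have mass at least
$$
(1-\beta/5)/4-r-c_1\beta\ge\beta/20 .
$$
The probes of a given matrix have mass $1/(2n)$, so two draws conflict with probability at least $\beta/(160n)$. Removing the added annotations loses at most $2c_1\beta\omega$, which is at most half of this when $c_1$ is small. Lemma A.2 again bounds the error by $C/a\le\alpha$.

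**The adaptive attack.** In both constructions, $cm/\beta^2\ge c_\alpha n^3\log^2K$. Let $N\le cm/\beta^2$. Under $\mathcal Q$, the adversary does nothing. Under $\mathcal P$, it draws $\theta$ from the posterior law that the planted model assigns to the observed sample. It applies the rule for $\theta$ if the budget allows, and otherwise does nothing.

Suppose first that the sample really comes from the planted model, and let $p^*$ be the probability that the rule is affordable. On that event the output coincides with a sample from the uniform mixture of the $\nu_\theta^N$. The two laws are thus within $1-p^*$ in TV. By Lemma C.1, the planted prior can be replaced by a prior on $\mathcal P$ at a cost of $1/200$. Hence
$$
R_N^{\rm ad}\ge p^*-\tfrac1{200}.
$$

Affordability depends on a binomial count with success probability in $[1/8,1/4]$: the number of kept points in the first construction, and the number of mismatches in the second. It holds whenever this count falls on the favorable side of its mean. For a centered variable $S$, Hölder's inequality gives
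$$
\mathbb P(S>0)\ge\frac{(\mathbb E|S|)^2}{4\,\mathbb ES^2}\ge\frac{(\mathbb ES^2)^2}{4\,\mathbb ES^4}.
$$
These binomial laws have kurtosis at most $43/7$, so $p^*\ge1/25$ and $R_N^{\rm ad}\ge1/30$.

The budget also leaves a margin of at least $N\beta/16$ around the mean. If $N\ge n^2$, Chebyshev's inequality gives $p^*\ge1-64/a^2$, and so $R_N^{\rm ad}\ge9/10$. ∎
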